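\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[Dense lattices in single exponential time]{On the construction of lattices of density $n^{3-o(1)}2^{-n}$ in single exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moustrou showed that, for infinitely many $n$, a lattice of packing density $0.89\,n\log\log n\,2^{-n}$ can be found with $\exp((1.5+o(1))n\log n)$ operations. We give a deterministic algorithm which, in every large dimension $n$, constructs a lattice of density at least $n^{3-o(1)}2^{-n}$ with $2^{(2+o(1))n}$ operations. This exceeds the best published lower bound, effective or not, by a factor $n^{1-o(1)}$. The lattices are lifted from codes, are invariant under a large abelian group, and are deformed along the subspace fixed by this group.
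\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta_n$ be the largest density of a lattice sphere packing in dimension $n$. The Minkowski--Hlawka theorem \cite{Hla} gives $2^n\Delta_n\geq2$. Rogers \cite{Rog} replaced the right-hand side by $cn$, and Venkatesh \cite{Ven} by $cn\log\log n$ for infinitely many $n$. Klartag \cite{Kla} then reached $cn^2$ by letting an ellipsoid evolve at random among the points of a lattice. Combining the last two methods, Abuya, Gargava and Zhao \cite{AGZ} obtained $cn^2\log\log n$ for infinitely many $n$, and Gargava, Gr\"obner and Simkin \cite{GGS} extended this to all large $n$. As reported in \cite{AGZ}, Venkatesh has conjectured that $2^n\Delta_n\leq n^2(\log n)^{O(1)}$.

These are existence theorems. The problem of finding a dense lattice by a finite computation was treated, by lifting codes, by Rush \cite{Rus} for the Minkowski--Hlawka bound and by Gaborit and Z\'emor \cite{GZ} for a linear bound. Moustrou \cite{Mou} proved that, for infinitely many $n$, density $0.89\,n\log\log n\,2^{-n}$ can be attained with $\exp((1.5+o(1))n\log n)$ binary operations. Related constructions over other rings are given in \cite{Cam,GS}.

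We improve the density, the running time and the set of dimensions in Moustrou's theorem.

\begin{theo}\label{main}
There are a constant $c_0$ and a deterministic algorithm which, for every large enough $n$, computes a rational Gram matrix of an $n$-dimensional lattice $\Lambda$ with
$$\Delta(\Lambda)\geq\frac{n^3}{2^n}\exp\left(-c_0(\log n)^{2/3}\log\log n\right).$$
It uses $2^{(2+o(1))n}$ binary operations.
\end{theo}

In particular the conjectured upper bound is false. Up to a factor $2^{o(n)}$, the running time is what the algorithm of Micciancio and Voulgaris \cite{MV} needs to compute the density of a single given lattice.

Three ingredients enter the proof. The first is the principle of \cite{AGZ}: if a lattice is invariant under a group $G$, Klartag's method should give for $2^n\Delta$ about $|G|$ times the dimension of the space of invariant quadratic forms. For cyclotomic lattices this product is $O(n^2\log\log n)$. We use instead an abelian group of order $n^{1-o(1)}$ which fixes pointwise a subspace of dimension $K=n^{1-o(1)}$. Deforming only this subspace gives about $|G|K^2$.

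Such an action is not free, and the invariant subspaces may contain too many short vectors. As in \cite{GGS}, where cyclic groups are used, we sort the vectors according to the cyclotomic components on which they are supported, and we rescale the components. The second ingredient, which is the main new point, is an explicit sum of permutation lattices for which every proper support is negligible although $K$ is large (Proposition \ref{base}).

The third ingredient removes the randomness. Klartag's Brownian motion is replaced by a walk guided by a potential, in the spirit of deterministic discrepancy minimization \cite{LRR}. The codes are chosen by conditional expectations, as Porat and Rothschild \cite{PR} did for the Gilbert--Varshamov bound. Our expectations are sums over $\exp(\Theta(n\log n))$ vectors, and we evaluate them without enumeration through the duplication formula for theta series. This classical identity was used algorithmically in \cite{ADRS,EK}.

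Since $|G|\leq n$ and $K\leq n$, our construction cannot go beyond $n^3 2^{-n}$. We do not obtain a subexponential running time, nor a symplectic version like the one in \cite{Mou}.

Section 2 introduces permutation lattices and the lifting of codes. The base lattice is built in Section 3. The density is estimated in Section 4, and the complexity in Section 5.

\section{Notations and preliminaries}

\subsection{Lattices in Euclidean spaces}

Let $B(\rho)$ be the ball of radius $\rho$ centered at $0$, and $\omega_j$ the volume of the unit ball in dimension $j$. By Stirling's formula,
\begin{equation}\label{stirling}
\omega_j\leq(2\pi e/j)^{j/2}\ \text{ for all }j,\qquad \omega_j\geq j^{-1}(2\pi e/j)^{j/2}\ \text{ for large }j.
\end{equation}
A lattice $\Lambda$ of rank $j$, whose shortest nonzero vectors have length $\mu$ and whose fundamental regions have volume $\Vol(\Lambda)$, has density $\Delta(\Lambda)=2^{-j}\omega_j\mu^j/\Vol(\Lambda)$.

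Let $\tau$ be the covering radius of $\Lambda$, and let $\mathcal E\supset B(\rho)$ be an ellipsoid centered at $0$. The Voronoi cells of the points of $\Lambda\cap\mathcal E$ lie in $(1+\tau/\rho)\mathcal E$, so
\begin{equation}\label{count}
|\Lambda\cap\mathcal E|\leq(1+\tau/\rho)^j\Vol(\mathcal E)/\Vol(\Lambda).
\end{equation}

We use Hadamard's inequality in the following form: if $\Lambda$ is generated by unit vectors, then $\Vol(\Lambda)^2$ is at most the Gram determinant of any linearly independent set of these generators. To see this, complete the set by further generators to a basis of the space.

\subsection{Permutation lattices}

Let $k,r\geq2$, $m=3^k$ and $G=(\Z/m\Z)^r$. Let $A$ be the group of characters of $G$, written additively. A subset of $A$ is \emph{rational} if it is stable under multiplication by $(\Z/m\Z)^*$, that is, if it is a union of Galois orbits. For $0\leq j<k$ the \emph{level} $A_j$ is $3^jA\setminus3^{j+1}A$, and $A_k=\{0\}$.

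For a subgroup $C\subset A$, let $P_C=\Z[G/C^\perp]$, the elements of $G/C^\perp$ being an orthonormal basis. Its characters are the elements of $C$, each occurring once. A \emph{permutation lattice} is an orthogonal sum $P=\bigoplus_{C\in\mathcal S}P_C$, where $\mathcal S$ is a list of subgroups, with repetitions allowed. Let $t_\chi$ be the number of $C\in\mathcal S$ containing $\chi$, and $n_T=\sum_{\chi\in T}t_\chi$.

The \emph{support} of $x=(x_C)\in P\otimes\R$ is the set of $\chi$ such that $\chi(x_C)\neq0$ for some $C\ni\chi$. It is rational if $x\in P$. For rational $T$, the vectors with support contained in $T$ form a subspace $E_T$ of dimension $n_T$. The orthogonal projection on $E_T$ is
$$\Pi_T=\frac1{|G|}\sum_{g\in G}\Big(\sum_{\chi\in T}\chi(g)\Big)g,$$
so $|G|\Pi_T$ is an integer matrix. We put $h_C(T)=\log\big(\Vol(P_C\cap E_T)^2\big)$. This depends only on $T\cap C$, and is $0$ if $T\cap C$ is empty.

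For nonempty rational $T$, let $\mathcal O_T\subset\C^T$ be the ring generated by the vectors $v_g=(\chi(g))_{\chi\in T}$. It is a lattice of rank $|T|$, spanned by the $v_g$. Define $d(T)$ by
$$\Vol(\mathcal O_T)^2=|T|^{|T|}e^{-|T|d(T)}.$$
Since the $v_g$ have length $\sqrt{|T|}$, Hadamard's inequality gives $d(T)\geq0$.

\begin{lemm}\label{hadamard}
For a nonempty rational $T\subset C$, we have
$$h_C(T)=h_C(C\setminus T)=|T|\log\frac{|C|}{|T|}+|T|d(T).$$
\end{lemm}

\begin{proof}
The lattice $P_C$ is self-dual. Hence $\Pi_TP_C$ is the dual of $P_C\cap E_T$, and $\Vol(\Pi_TP_C)\Vol(P_C\cap E_{C\setminus T})=1$. Comparing Gram matrices shows that $\sqrt{|C|}\,\Pi_TP_C$ is isometric to $\mathcal O_T$.
\end{proof}

We have $d(T)=0$ when $T$ is a subgroup. But a proper subgroup has at least three times its share of elements in $3A$. The next lemma extends this remark to all rational sets. From now on, $\beta=10^{-7}$.

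\begin{lemm}\label{gap}
If $T$ is rational and $0<|T|\leq0.9|A|$, then
$$d(T)+\beta\,\frac{|T\cap3A|}{|T|}\geq3^{1-r}\beta.$$
\end{lemm}

\begin{proof}
We may assume that $T$ minimizes the left-hand side among such sets. Let $C$ be the subgroup generated by $T$, and $x=|T|/|C|$.

Suppose first that $x>0.9$, and put $y=1-x$. Then $C\neq A$, so $C$ does not map onto $A/3A$, and $|C\cap3A|\geq3^{1-r}|C|$. Thus $|T\cap3A|/|T|\geq3^{1-r}-y$. By Lemma \ref{hadamard}, $xd(T)\geq y\log(1/y)-x\log(1/x)\geq y$, and the result follows.

Suppose now that $x\leq0.9$. Let $\Gamma$ be the Gram matrix of the unit vectors $v_g/\sqrt{|T|}$, $g\in G/C^\perp$. We claim that its off-diagonal entries lie in $[-\frac12,\frac12]$. Fix $g\notin C^\perp$, and split $T$ into the rational sets $T_0=\{\chi\in T:\chi(g)=1\}$ and $T_1=T\setminus T_0\neq\emptyset$. For $\chi\in T$, the values $\chi(g)$ of a given order are equidistributed among the roots of unity of that order. The mean of these roots is $-\frac12$ for the order $3$, and $0$ for the higher orders. So it suffices to show that $|T_0|\leq|T|/2$.

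Assume the contrary. The kernel of the projection $\mathcal O_T\to\mathcal O_{T_0}$ contains $(v_g-1)\mathcal O_T$, which is the image of $\mathcal O_{T_1}$ under multiplication by $(\chi(g)-1)_{\chi\in T_1}$. The geometric mean of $|\zeta-1|$ over the roots of order $3^j$ is $3^{1/\phi(3^j)}\leq\sqrt3$. Hence
$$\Vol(\mathcal O_T)^2\leq3^{|T_1|}\Vol(\mathcal O_{T_0})^2\Vol(\mathcal O_{T_1})^2.$$
Minimality gives $|T|d(T)\leq|T_0|d(T_0)+|T_1|d(T_1)$, so
$$|T_0|\log\frac{|T|}{|T_0|}+|T_1|\log\frac{|T|}{|T_1|}\leq|T_1|\log3.$$
As $|T_1|\leq|T|/2$, the left-hand side is at least $|T_1|\log4$ by concavity of the entropy. This contradiction proves the claim.

Put $N=\Gamma-I$. Since $x\Gamma$ is an orthogonal projection, $N$ has operator norm at most $1/x$, and the squares of the entries in each row of $N$ add up to $1/x-1$. Let $\theta=1/100$. Choose $J\subset G/C^\perp$ by keeping each element independently with probability $\theta x$, and let $N_J$, $\Gamma_J$ be the principal submatrices. With $S=\theta^2(1-x)|T|$, we have $\tr N_J=0$ and
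$$\E\tr N_J^2=S,\qquad|\E\tr N_J^3|\leq\theta S,\qquad\E\tr N_J^4\leq(\tfrac14+2\theta+\theta^2)S.$$
Indeed $\E\tr N_J^i=(\theta x)^i\tr N^i$ for $i=2,3$. In the fourth moment, the closed walks with two vertices contribute at most $S/4$, by the claim. Those with three vertices contribute at most $2(\theta x)^3|C|(1/x-1)^2\leq2\theta S$. All these walks have nonnegative weight, so those with four vertices contribute at most $(\theta x)^4\tr N^4\leq\theta^2S$.

The polynomial $f(u)=u-\frac14u^2-\frac12u^3+\frac34u^4$ vanishes at $-1$, and for $u>-1$,
$$f(u)=u-\tfrac12u^2+\tfrac13u^3+u^2\left(\tfrac14-\tfrac56u+\tfrac34u^2\right)\geq\log(1+u).$$
So the product of the nonzero eigenvalues of $\Gamma_J$ is at most $\exp(\tr f(N_J))$. Moreover
$$\E\tr f(N_J)\leq\left(-\tfrac1{16}+2\theta+\tfrac34\theta^2\right)S\leq-S/25.$$
For some $J$, this product is therefore at most $e^{-S/25}$. It is the sum of the principal minors of $\Gamma_J$ whose order is the rank of $\Gamma_J$, so one of them lies in $(0,e^{-S/25}]$. Hadamard's inequality gives $d(T)\geq S/(25|T|)\geq4\beta$.
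\end{proof}

\subsection{Invariant lattices constructed from codes}\label{codes}

We adapt the cyclotomic Construction A of \cite{Mou}. Let $P$ be a permutation lattice, $\chi\in A$, and $p\equiv1\bmod m$ a prime. Choose a prime ideal $\mathfrak P$ of $\Z[\zeta_m]$ above $p$. The map
$$\pi_p:P\to\F_p^{t_\chi},\qquad x\mapsto\big(\chi(x_C)\bmod\mathfrak P\big)_{C\ni\chi}$$
is onto, and $G$ acts by scalars on its image. A \emph{code} will be a hyperplane $H\subset\F_p^{t_\chi}$. Its lift $\pi_p^{-1}(H)$ is a $G$-invariant sublattice of index $p$.

\begin{lemm}\label{lift}
Let $x\in P$ with $\chi\in\supp x$, and suppose that the $\ell^1$-norm of $x$ is at most $p^{1/m}$. Then the proportion of codes whose lift contains $x$ is less than $1/p$.
\end{lemm}

\begin{proof}
Some $\chi(x_C)$ is a nonzero algebraic integer, of absolute norm at most $p^{\phi(m)/m}<p$. So $\pi_p(x)\neq0$, and the proportion is $(p^{t_\chi-1}-1)/(p^{t_\chi}-1)$.
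\end{proof}

\section{A base lattice with a large fixed subspace}

From now on $n$ is large, and asymptotic notation refers to $n\to\infty$. For an integer $r$, put $k=r^2$ and $L=\lceil4\log_3r\rceil$. We take the largest $r$ such that $3^{r^3+4kL}\leq n$. Then $|G|=3^{r^3}$, and $t=n/|G|$ satisfies
\begin{equation}\label{param}
3^{4kL}\leq t\leq3^{O(kL)},\qquad kL=O\big((\log n)^{2/3}\log\log n\big).
\end{equation}
We put $\eta=3^{-r-1}\beta$ and $\nu_T=\min(n_T,n-n_T)$.

\begin{prop}\label{base}
One can compute in time $n^{O(1)}$ a permutation lattice $P$ of rank $n$ and positive multiples $W_0,\dots,W_k\leq n^3$ of $|G|$ with the following properties. Let $\Lambda_0$ be $P$ with its scalar product multiplied by $W_j$ on each $E_{A_j}$.
\begin{enumerate}
\item[(i)] The dimension $K=t_0$ of the fixed subspace satisfies $\frac13n3^{-3kL}\leq K\leq2n3^{-kL}$, and $t/2\leq t_\chi\leq K$ for all $\chi$.
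\item[(ii)] For every nonempty rational $T$,
$$\Vol(\Lambda_0\cap E_T)\geq\Vol(\Lambda_0)^{n_T/n}\,(n/n_T)^{n_T/2}\,e^{\eta\nu_T}.$$
\end{enumerate}
\end{prop}

The factor $(n/n_T)^{n_T/2}$ is what is needed to compensate for the larger volume of balls in lower dimension.

We first define $P$. Put $\ell_j=jr$ for $0\leq j\leq3$, and $s_3=r$. For $4\leq i\leq k$, put
$$s_i=\lceil r/\sqrt i\,\rceil+L+1,\qquad\ell_i=\ell_{i-1}+s_i+L.$$
For $i\geq3$, let $b_i=\ell_i-is_i$. The $s_i$ are nonincreasing, $b_3=0$, and $b_i-b_{i-1}=(i-1)(s_{i-1}-s_i)+L$. Comparison with an integral gives $\ell_i\leq3r+2r(\sqrt i-\sqrt3)+(2L+2)i$. Hence, for $i\geq4$,
\begin{equation}\label{numbers}
s_i+2L\leq r,\qquad b_i\geq1.4r+(i-4)L,\qquad is_i\geq b_i+0.4r,
\end{equation}
and $kL\leq\ell_k\leq3kL$.

Identify $A$ with the additive group of the Galois ring $R=(\Z/m\Z)[\xi]/(F)$, where $F$ is monic of degree $r$ and irreducible modulo $3$. The group $R^*$ is transitive on each level. For $3\leq i\leq k$, let $C_i$ be the subgroup generated by $3^iA$ and $1,\xi,\dots,\xi^{s_i-1}$. Thus $C_3=A$ and $|C_i|=3^{is_i+r(k-i)}$. The summands of $P$ are as follows.
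\begin{itemize}
\item For $i\geq4$, the lattice $\bigoplus_{u\in(R/3^iR)^*}P_{uC_i}$ has rank at most $|G|3^{is_i}\leq n3^{-b_i}$. We take as many copies of it as fit in rank $n3^{-b_i}$, so they fill at least half of this rank. Their summands are said to be of \emph{type $i$}.
\item We add as many copies of $P_A=\Z[G]$ as fit in total rank $n$. These are of \emph{type $3$}, and their number is denoted by $t'$.
\item We complete the rank to $n$ with fewer than $|G|$ copies of $P_{\{0\}}=\Z$.
\end{itemize}
By \eqref{param} and \eqref{numbers},
\begin{equation}\label{regular}
n-t'|G|=O(3^{-1.4r}n).
\end{equation}
The number of summands of a given type containing $\chi$ depends only on the level of $\chi$. We show that one type dominates at each level. Put $\eps_0=12r^{-4}$.

\begin{lemm}\label{dominant}
Let $\chi\in A_j$, and let $t_\chi^*$ be the number of summands of type $j^*=\max(j,3)$ containing $\chi$. Then
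$$\tfrac13n3^{-\ell_j}\leq t_\chi^*|A_j|\leq n3^{-\ell_j}\qquad\text{and}\qquad t_\chi\leq(1+\eps_0)t_\chi^*.$$
\end{lemm}

\begin{proof}
The proportion of $C_i$ lying in $3^jA$ is $3^{-js_i}$ if $j\leq i$, and $3^{-is_i-r(j-i)}$ if $j\geq i$. At least two thirds of these elements lie in $A_j$. Taking $i=j^*$ gives the first assertion.

For $i>j^*$ we have $b_i+js_i=\ell_i-(i-j)s_i\geq\ell_j+(i-j^*)L$. For $3\leq i<j$ we have $\ell_i+r(j-i)\geq\ell_j+(j-i)L$, by \eqref{numbers}. So type $i$ contributes at most $n3^{-\ell_j-|i-j^*|L}$ to $t_\chi|A_j|$. The copies of $\Z$ contribute only when $j=k$, and at most $n/t\leq n3^{-\ell_k-L}$. All the contributions other than that of type $j^*$ add up to at most $4\cdot3^{-L}n3^{-\ell_j}$, and $3^{-L}\leq r^{-4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
Assertion (i) follows from Lemma \ref{dominant} and \eqref{regular}. For (ii), we define weights by
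$$\iota(\chi)=\frac1{t_\chi}\sum_{C\in\mathcal S,\ C\ni\chi}\log\frac n{|C|t_\chi},\qquad w(\chi)=\iota(\chi)+\beta\mathbf 1_{3A}(\chi).$$
They depend only on the level of $\chi$, and $\iota\geq0$ by Jensen's inequality.

Every logarithm in this sum is at most $\log(2|G|)=O(r^3)$. For $C$ of type $3$, it is at most $\log(n/(t'|G|))=O(3^{-1.4r})$. For $\chi\in A_j$ and $C$ of type $j\geq4$, it is at most $(b_j+1)\log3$, by Lemma \ref{dominant}. Since $\eps_0r^3=o(1)$, we get
\begin{equation}\label{weights}
w(\chi)\leq\begin{cases}\beta+o(1)&\text{if }\chi\in A_j,\ j\leq3,\\ b_j\log3+2&\text{if }\chi\in A_j,\ j\geq4.\end{cases}
\end{equation}
The same bounds and \eqref{regular} give $\sum t_\chi\iota(\chi)=O(r^33^{-1.4r}n)$. Hence
$$\bar w:=\frac1n\sum_{\chi\in A}t_\chi w(\chi)=(1+o(1))3^{-r}\beta.$$
Put $h(T)=\sum_{C\in\mathcal S}h_C(T)$. We claim that
\begin{equation}\label{surplus}
\sigma(T):=h(T)+\sum_{\chi\in T}t_\chi(w(\chi)-\bar w)-n_T\log\frac n{n_T}\geq3^{-r}\beta\,\nu_T.
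\end{equation}

\emph{First case: $|T|\leq0.9|A|$.} Let $a_C=|T\cap C|$, so that $\sum_Ca_C=n_T$. By Lemma \ref{hadamard},
$$h(T)\geq\sum_Ca_C\log\frac{|C|}{a_C}+t'|T|d(T).$$
The geometric mean of the $t_\chi$ over $T\cap C$ is at most $n_T/a_C$, so
$$\sum_{\chi\in T}t_\chi\iota(\chi)=\sum_C\sum_{\chi\in T\cap C}\log\frac n{|C|t_\chi}\geq\sum_Ca_C\log\frac{n\,a_C}{|C|\,n_T}.$$
Adding these inequalities and applying Lemma \ref{gap}, we obtain
\begin{align*}
\sigma(T)+\bar wn_T&\geq t'|T|d(T)+\beta\,n_{T\cap3A}\\
&\geq3^{1-r}\beta\,t'|T|+\beta\sum_{\chi\in T\cap3A}(t_\chi-t')\geq\frac{3^{1-r}\beta}{1+\eps_0}\,n_T.
\end{align*}
The last step uses $t_\chi\leq(1+\eps_0)t'$ on $A_0$. This proves \eqref{surplus} in this case.

\emph{Second case: $U=A\setminus T$ has $|U|<0.1|A|$.} We have $h(T)=h(U)$, $n_T\log(n/n_T)\leq n_U$ and $\bar w\geq0$. So
$$\sigma(T)\geq h(U)-\sum_{\chi\in U}t_\chi(w(\chi)+1).$$
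Each summand of type $3$ contributes at least $|U|\log10$ to $h(U)$. For a summand $C$ of type $j\geq4$, we have
\begin{equation}\label{charge}
h_C(U)+|U\cap C\cap A_0|\geq|U\cap C\cap A_j|\,js_j\log3.
\end{equation}
Indeed, let $x$ and $x_j\leq3^{-js_j}$ be the proportions of $C$ lying in $U$ and in $U\cap A_j$. If $x\leq1/e$, then $h_C(U)/|C|\geq x\log(1/x)\geq x_j\log(1/x_j)$, which suffices. If $x>1/e$, then $|U\cap C\cap A_0|/|C|\geq1/e-3^{-s_j}\geq\frac14$, while $x_jjs_j\log3\leq\frac14$.

Summing \eqref{charge} and using Lemma \ref{dominant}, we find
$$h(U)\geq(\log10-\eps_0)\,t'|U|+\sum_{j\geq4}\frac{js_j\log3}{1+\eps_0}\,n_{U\cap A_j}\geq\sum_{\chi\in U}t_\chi(w(\chi)+2).$$
The last inequality holds term by term, by \eqref{weights}. For the levels $j\leq3$ we use $\log10>2.3$, and for the others $js_j\geq b_j+0.4r$ and $\eps_0b_j=o(1)$. Thus $\sigma(T)\geq n_U$, and \eqref{surplus} is proved.

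Finally, take for $W_j$ a multiple of $|G|$ equal to $(1+O(1/n))\,n|G|e^{w(\chi)}$, where $\chi\in A_j$. It is at most $n^3$, because $e^{w}\leq3|G|$. We have
$$2\log\Vol(\Lambda_0\cap E_T)=h(T)+\sum_jn_{T\cap A_j}\log W_j,$$
and therefore
$$2\log\Vol(\Lambda_0\cap E_T)-\frac{2n_T}n\log\Vol(\Lambda_0)=n_T\log\frac n{n_T}+\sigma(T)+O(\nu_T/n).$$
Now (ii) follows from \eqref{surplus}. The construction involves $n^{O(1)}$ integers and logarithms, the latter to precision $n^{-O(1)}$, so it takes polynomial time.
\end{proof}

\section{The density of invariant lattices constructed from codes}

Lengths $\|\cdot\|$ and volumes now refer to $\Lambda_0$. We write $x=(z,y)$, where $y\in E_{\{0\}}$ is the fixed component and $z\in E_{A\setminus\{0\}}$. For $x\in\Lambda_0$, both $\|z\|^2$ and $\|y\|^2$ are integers, since $|G|$ divides the $W_j$.

Let $X=n^{22m}$. Since $m\leq\log X$, the Siegel--Walfisz theorem \cite{IK} shows that $[X,2X]$ contains $(1+o(1))X/(\phi(m)\log X)\geq2n$ primes congruent to $1$ modulo $m$. To each Galois orbit $O\subset A$ we attach a set of these primes, whose product $I_O$ satisfies
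$$n^{10n_O}\leq I_O\leq2X\,n^{10n_O}.$$
At most $2n$ primes are needed in all, so we can take these sets disjoint. For each prime $p$ attached to $O$, we define $\pi_p$ as in Section \ref{codes}, with some $\chi\in O$. For rational $T$, put $I_T=\prod_{O\subset T}I_O$.

\begin{defi}
The family $\mathcal L$ consists of the lattices $\bigcap_p\pi_p^{-1}(H_p)\subset\Lambda_0$, where a code $H_p$ is chosen for each attached prime $p$.
\end{defi}

These lattices are $G$-invariant and have volume $I_A\Vol(\Lambda_0)$. We put
$$\eps=1/\log K,\qquad\kappa=\lceil(1+\eps)K/2\rceil.$$

\begin{theo}\label{density}
There are $\Lambda\in\mathcal L$ and a positive definite quadratic form $q$ on $E_{\{0\}}$ such that $\Lambda$, equipped with the form $\|z\|^2+q(y)$, has density at least $c\,\eps^2|G|K^22^{-n}$. Here $c>0$ is an absolute constant.
\end{theo}

The proof needs a mean value estimate and a deformation lemma. Put
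$$V_T=\frac{\omega_{n_T}\rho^{n_T}}{I_T\Vol(\Lambda_0\cap E_T)},$$
where the radius $\rho$ is chosen so that $\eps|G|/20\leq V_A\leq\eps|G|/10$. We have $1\leq W_j\leq n^3$ and $|A|\log(2X)=o(n)$, so $n^{10}\leq\rho\leq n^{12}$. In particular we can take $\rho^2$ to be an integer. Define
$$\psi(z,y)=\min\left(1,\Big(\frac{\rho^2-\|z\|^2}{\|y\|^2}\Big)^{\kappa}\right)\qquad\text{if }\|z\|<\rho\text{ and }\|y\|\leq n^9\rho,$$
with the value $1$ when moreover $y=0$, and put $\psi=0$ elsewhere. Let $e(x)=|G|$ if $\supp x=A$, and $e(x)=1$ otherwise. The $G$-orbit of $x$ has at least $e(x)$ elements. We set
$$\Psi(\Lambda)=\sum_{x\in\Lambda\setminus\{0\}}\frac{\psi(x)}{e(x)},\qquad\Psi_0=\sum_{x\in\Lambda_0\setminus\{0\}}\frac{\psi(x)}{e(x)I_{\supp x}}.$$

\begin{lemm}\label{mean}
If the codes are independent and uniform, then $\E\,\Psi(\Lambda)\leq\Psi_0<1$.
\end{lemm}

\begin{proof}
A vector with $\psi(x)>0$ has $\ell^1$-norm at most $n^{22}$ in the basis of $P$. So Lemma \ref{lift} gives the first inequality.

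The lattice $\Lambda_0\cap E_T$ contains the images of this basis under $|G|\Pi_T$. They span $E_T$ and have length at most $n^{5/2}$, so its covering radius is at most $n^4$. For $0<\lambda<1$, the set $\{\psi>\lambda\}$ lies in the ellipsoid $\|z\|^2+\lambda^{1/\kappa}\|y\|^2\leq\rho^2$. By \eqref{count},
$$\frac1{I_T}\sum_{x\in\Lambda_0\cap E_T}\psi(x)\leq2V_T\int_0^1\lambda^{-K/(2\kappa)}\,d\lambda\leq\frac{4V_T}\eps.$$
Hence $\Psi_0\leq0.4+\frac4\eps\sum_{T\neq\emptyset,A}V_T$.

By \eqref{stirling} and Proposition \ref{base}(ii),
$$V_T\leq(nV_A)^{n_T/n}\,\frac{I_A^{n_T/n}}{I_T}\,e^{-\eta\nu_T}.$$
Since $t_\chi\geq t/2$, the middle factor is at most $(2X)^{|A\setminus T|n_T/n}\leq(2X)^{2\nu_T/t}$. By \eqref{param}, $\log(2X)=o(\eta t)$. So $V_T\leq n^2e^{-\eta\nu_T/2}$. There are at most $2n^j$ sets $T$ with $\min(|T|,|A\setminus T|)=j$, and they have $\nu_T\geq jt/2$. Therefore
$$\sum_{T\neq\emptyset,A}V_T\leq2n^2\sum_{j\geq1}\big(ne^{-\eta t/4}\big)^j=o(\eps).\qedhere$$
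\end{proof}

The next lemma is a deterministic form of Klartag's argument \cite{Kla}. As in his process, the points reached by the ellipsoid are held in place, and the volume grows by concavity of $\log\det$. Traces and determinants of forms are taken relative to $\|\cdot\|^2$.

\begin{lemm}\label{walk}
Let $Y\subset E_{\{0\}}\setminus\{0\}$ be finite, and let $\gamma_y>0$ satisfy $\sum_{y\in Y}(\gamma_y/\|y\|^2)^\kappa\leq1$. There is a quadratic form $q\geq K^{-17}\|\cdot\|^2$ on $E_{\{0\}}$ such that $q(y)\geq\gamma_y$ for all $y\in Y$, and $(\det q)^{-1/2}\geq e^{-15}\eps K^2$.
\end{lemm}

\begin{proof}
Put $\delta=K^{-2}$. For a positive definite form $q$, let
$$\lambda_y=(\gamma_y/q(y))^\kappa,\qquad\Phi=\sum_{y\in Y}\lambda_y,\qquad\Theta=\tr q^{-1}.$$
Call $y$ \emph{active} if $q(y)\leq\gamma_y$. There are at most $\Phi$ active points. We start from $q=\|\cdot\|^2$, and describe a step that can be made whenever $\Phi\leq\eps K^2$.

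Take coordinates in which $q$ is the standard form. Let $u_y=y/\sqrt{q(y)}$, and let $D$ be the matrix of $\|\cdot\|^2$, so that $\Theta=\tr D$. Consider the symmetric matrices $M$ satisfying
$$\tr M=\tr(DM)=\sum_y\lambda_y\langle Mu_y,u_y\rangle=0,$$
and $\langle Mu_y,u_y\rangle=0$ for every active $y$. They form a space of dimension at least $(1-2\eps)K^2/2$. If $M$ runs through a basis of this space which is orthonormal for $\tr(MM')$, Bessel's inequality gives $\sum_M\langle Mu_y,u_y\rangle^2\leq1$ for each $y$. So one element of the basis satisfies
$$\sum_y\lambda_y\langle Mu_y,u_y\rangle^2\leq\frac{2\Phi}{(1-2\eps)K^2}.$$
We replace $q$ by the form with matrix $I+\delta M$. This multiplies $q(y)$ by $1+\delta\langle Mu_y,u_y\rangle\geq1-\delta$, and does not change it if $y$ is active. So $q(y)\geq(1-\delta)\gamma_y$ holds at all times.

By Taylor's formula, the step multiplies $\Phi$ by at most
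$$1+\frac{\kappa(\kappa+1)(1-\delta)^{-\kappa-2}}{(1-2\eps)K^2}\,\delta^2\leq\exp\big((1+5\eps)\delta^2/4\big).$$
Since $\log\det(I+\delta M)\leq-\delta^2/2+\delta^3/3$, it multiplies $(\det q)^{-1/2}$ by at least $\exp((1-\eps)\delta^2/4)$. Since $(I+\delta M)^{-1}\leq I-\delta M+2\delta^2I$, it multiplies $\Theta$ by at most $1+2\delta^2$.

We make $\lfloor4\delta^{-2}(1-6\eps)\log(\eps K^2)\rfloor$ steps. This is possible, because $\Phi\leq(\eps K^2)^{1-\eps}\leq\eps K^2/2$ throughout. At the end, $\Theta\leq K(\eps K^2)^8\leq K^{17}/2$, and
$$(\det q)^{-1/2}\geq(1-o(1))(\eps K^2)^{1-7\eps}\geq(1-o(1))e^{-14}\eps K^2.$$
The form $(1+2\delta)q$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
By Lemma \ref{mean}, some $\Lambda\in\mathcal L$ has $\Psi(\Lambda)<1$. The function $\psi$ is $G$-invariant, so its sum over a set of representatives of the nonzero orbits in $\Lambda$ is less than $1$. In particular $\psi<1$ on $\Lambda\setminus\{0\}$, and every nonzero $(z,0)\in\Lambda$ has $\|z\|\geq\rho$.

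Let $Y$ be the set of $y\neq0$ such that $\|y\|\leq n^9\rho$ and $(z,y)\in\Lambda$ for some $z$ with $\|z\|<\rho$. Let $\gamma_y$ be the largest value of $\rho^2-\|z\|^2$ over these $z$. Vectors with distinct fixed components lie in distinct orbits, so $\sum_Y(\gamma_y/\|y\|^2)^\kappa<1$. Take $q$ from Lemma \ref{walk}.

Let $(z,y)\in\Lambda$ be nonzero, with $\|z\|<\rho$. If $y\in Y$, then $q(y)\geq\gamma_y\geq\rho^2-\|z\|^2$. Otherwise $\|y\|>n^9\rho$, and $q(y)\geq\rho^2$. So the new form is at least $\rho^2$ on $\Lambda\setminus\{0\}$. The density is therefore at least
$$2^{-n}V_A(\det q)^{-1/2}\geq\frac{e^{-15}}{20}\,\eps^2|G|K^22^{-n}.\qedhere$$
\end{proof}

\section{The complexity of the construction}

\begin{prop}\label{complexity}
A lattice $\Lambda$ and a rational form $q$ as in Theorem \ref{density} can be computed deterministically with $2^{(2+o(1))n}$ binary operations.
\end{prop}

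We use the theorem of Micciancio and Voulgaris \cite{MV}: for a lattice of rank at most $n$ given by a rational basis, the Voronoi relevant vectors, and a closest vector to a given rational point, can be computed deterministically in time $4^n$ times a polynomial in the input size. It also applies to lattices given by a rational Gram matrix, since a positive definite rational form can be written in polynomial time as a sum of squares of rational linear forms. Recall Voronoi's criterion: a vector $x\in\Gamma\setminus2\Gamma$ is relevant if and only if $\pm x$ are the only shortest vectors of $x+2\Gamma$.

\begin{lemm}\label{theta}
Let $\Gamma$ be a lattice of rank at most $n$, given by an integer Gram matrix. The numbers of vectors of squared length $0,1,\dots,N$ in $\Gamma$ can be computed deterministically in time $4^n$ times a polynomial in $N$ and the input size.
\end{lemm}

\begin{proof}
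For $a\in\Gamma/2\Gamma$, let $\mu_a$ be the least squared length in the class $a$, and write
$$\vartheta_a(\xi)=\sum_{x\in a}\xi^{\|x\|^2}=\xi^{\mu_a}f_a(\xi).$$
The map $(x,x')\mapsto(u,u')=(\frac{x+x'}2,\frac{x-x'}2)$ is a bijection from $a\times a$ to the pairs in $\Gamma^2$ with $u+u'\in a$, and $\|x\|^2+\|x'\|^2=2\|u\|^2+2\|u'\|^2$. This gives $\mu_a\leq\mu_b+\mu_{a+b}$ for all $b$, and the duplication formula
\begin{equation}\label{duplication}
f_a(\xi)^2=\sum_{b\in\Gamma/2\Gamma}\xi^{2(\mu_b+\mu_{a+b}-\mu_a)}f_b(\xi^2)f_{a+b}(\xi^2).
\end{equation}

We first compute the $\mu_a$. If $a\neq0$ contains no relevant vector, it has two shortest vectors $x\neq\pm x'$, and the bijection gives $\mu_a=\mu_b+\mu_{a+b}$ for some $b\neq0,a$. By induction, $\mu_a$ is the distance from $0$ to $a$ in the Cayley graph of $\Gamma/2\Gamma$ whose edges are the relevant vectors, weighted by their squared lengths. This graph has $O(4^n)$ edges, and Dijkstra's algorithm applies.

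Next, $f_0(0)=1$. For $a\neq0$, the constant term of \eqref{duplication} expresses $f_a(0)^2-2f_a(0)$ in terms of the $f_b(0)$ with $\mu_b<\mu_a$. As $f_a(0)\geq2$, this determines all the constant terms.

Finally, if all the $f_a$ are known modulo $\xi^j$, then \eqref{duplication} gives their squares modulo $\xi^{2j}$, hence the $f_a$ themselves. Each doubling takes $O(4^n)$ products of truncated series. The coefficients have polynomial size, since distinct lattice points are at distance at least $1$. After $O(\log N)$ doublings, we read the result from $\sum_a\vartheta_a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complexity}]
By \eqref{param} and Proposition \ref{base}(i), both $|A|$ and $K\log(2X)$ are $o(n)$. The primes $p$, and the roots of unity modulo $p$ which define the ideals $\mathfrak P$, are found by exhaustive search in time $X^{O(1)}=2^{o(n)}$.

\emph{Choice of the codes.} We treat the primes one at a time. After $i$ choices, let $\Lambda_i$ be the intersection of the chosen lifts. We store it in Hermite normal form, which has polynomial size. Let $I_{T,i}$ be the product of the untreated primes dividing $I_T$, and put
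$$\Psi_i=\sum_{x\in\Lambda_i\setminus\{0\}}\frac{\psi(x)}{e(x)I_{\supp x,i}}.$$
By Lemma \ref{lift}, the average of $\Psi_{i+1}$ over the next code is at most $\Psi_i$. We try all the codes, of which there are at most $(2X)^K=2^{o(n)}$, and keep one minimizing $\Psi_{i+1}$. The final lattice satisfies $\Psi(\Lambda)\leq\Psi_0<1$.

To evaluate $\Psi_i$, it suffices by inclusion--exclusion to sum $\psi$ over $\Lambda_i\cap E_T$ for each of the $2^{o(n)}$ rational sets $T$. Now $\psi$ depends only on the integers $\|z\|^2$ and $\|y\|^2$, and vanishes unless both are at most $n^{42}$. With $Z=n^{43}$, consider the integral form $Z\|z\|^2+(Z+1)\|y\|^2$. It is less than $Z^2$ wherever $\psi>0$, and a value less than $Z^2$ determines both integers. So Lemma \ref{theta}, with $N=Z^2$, gives each sum exactly in time $4^nn^{O(1)}$.

\emph{Computation of $Y$.} The sums of the basis vectors of the summands $P_C$ form an orthogonal basis of $E_{\{0\}}$, with lengths at least $1$. In this basis, the fixed components of lattice vectors have coordinates in $|G|^{-1}\Z$. So there are $n^{O(K)}=2^{o(n)}$ candidates $y$ of length at most $n^9\rho$. For each of them, integer linear algebra decides whether some $(z,y)$ lies in $\Lambda$. If so, one closest vector computation in $\Lambda\cap E_{A\setminus\{0\}}$ gives the least $\|z\|^2$. This yields $Y$ and the $\gamma_y$.

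\emph{Computation of $q$.} We run the $O(K^4\log K)$ steps of Lemma \ref{walk} in this fixed basis. For rational $q$, the conditions on an increment $q'$ are rational linear equations, and the scalar product $\tr(q^{-1}q'q^{-1}q'')$ is rational. So an orthogonal basis, and its best element, are found exactly in time polynomial in $n$ and $|Y|$. Only the normalization needs a square root. We round the entries of the new form to multiples of $K^{-30}$, with error at most $K^{-30}$.

Since $q\geq K^{-17}\|\cdot\|^2$, each rounding multiplies the values of $q$ by $1+O(K^{-12})$. All the roundings together therefore change $\Phi$, $\Theta$, $\det q$ and the $q(y)$ by factors $1+O(K^{-6})$. The margins in the proof of Lemma \ref{walk} absorb these factors. The entries keep polynomial size, because a step multiplies the values of $q$ by at most $2$.

Altogether we perform $2^{o(n)}$ computations, each of cost at most $2^{(2+o(1))n}$.
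\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{base}(i) and \eqref{param},
$$\eps^2|G|K^2\geq\frac{n^3}{9\,t\,3^{6kL}(\log n)^2}\geq n^3\exp\left(-O\big((\log n)^{2/3}\log\log n\big)\right).$$
We conclude by Theorem \ref{density} and Proposition \ref{complexity}.
\end{proof}

\begin{thebibliography}{ADRS15}

\bibitem[AGZ26]{AGZ} E. B. Abuya, N. Gargava and Y. Zhao, \emph{Stochastically evolving ellipsoids with symmetries}, arXiv:2606.05105.

\bibitem[ADRS15]{ADRS} D. Aggarwal, D. Dadush, O. Regev and N. Stephens-Davidowitz, \emph{Solving the shortest vector problem in $2^n$ time via discrete Gaussian sampling}, STOC 2015.

\bibitem[Cam17]{Cam} A. Campello, \emph{Random ensembles of lattices from generalized reductions}, arXiv:1702.00608.

\bibitem[EK25]{EK} N. D. Elkies and J. Kieffer, \emph{Fast evaluation of Riemann theta functions in any dimension}, preprint, 2025.

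\bibitem[GZ07]{GZ} P. Gaborit and G. Z\'emor, \emph{On the construction of dense lattices with a given automorphisms group}, Ann. Inst. Fourier 57 (2007).

\bibitem[GGS26]{GGS} N. Gargava, M. Gr\"obner and M. Simkin, \emph{A cyclotomic gluing construction for lattice sphere packings}, arXiv:2610.12619.

\bibitem[GS21]{GS} N. Gargava and V. Serban, \emph{Dense packings via lifts of codes to division rings}, arXiv:2111.03684.

\bibitem[Hla43]{Hla} E. Hlawka, \emph{Zur Geometrie der Zahlen}, Math. Z. 49 (1943).

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, American Mathematical Society, 2004.

\bibitem[Kla25]{Kla} B. Klartag, \emph{Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid}, arXiv:2504.05042.

\bibitem[LRR17]{LRR} A. Levy, H. Ramadas and T. Rothvoss, \emph{Deterministic discrepancy minimization via the multiplicative weight update method}, IPCO 2017.

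\bibitem[MV13]{MV} D. Micciancio and P. Voulgaris, \emph{A deterministic single exponential time algorithm for most lattice problems based on Voronoi cell computations}, SIAM J. Comput. 42 (2013).

\bibitem[Mou16]{Mou} P. Moustrou, \emph{On the density of cyclotomic lattices constructed from codes}, arXiv:1603.00743.

\bibitem[PR11]{PR} E. Porat and A. Rothschild, \emph{Explicit nonadaptive combinatorial group testing schemes}, IEEE Trans. Inform. Theory 57 (2011).

\bibitem[Rog47]{Rog} C. A. Rogers, \emph{Existence theorems in the geometry of numbers}, Ann. of Math. 48 (1947).

\bibitem[Rus89]{Rus} J. A. Rush, \emph{A lower bound on packing density}, Invent. Math. 98 (1989).

\bibitem[Ven13]{Ven} A. Venkatesh, \emph{A note on sphere packings in high dimension}, Int. Math. Res. Not. (2013), no. 7.

\end{thebibliography}

\end{document}
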